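\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\OO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\fS}{\mathfrak S}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\avg}{avg}

\begin{document}
\title[The exceptional set for Kleinian circle packings]{The exceptional set in the local-global principle for Kleinian circle packings}
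\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fuchs, Stange and Zhang proved that, in a large class of integral Kleinian circle packings, all but $O(N^{1-\eta})$ of the admissible integers up to $N$ are curvatures. Their exponent $\eta>0$ is unspecified and is governed by a spectral gap. Under the same hypotheses we obtain every $\eta<(\delta-1)/6$, where $\delta$ is the Hausdorff dimension of the limit set. The main ingredients are a mean square bound for shifted theta series of different levels, and a moment argument which makes the exponent independent of the spectral gap.
\end{abstract}
\maketitle

\section{Introduction}

The curvatures of an integral circle packing obey congruence conditions. This paper concerns the integers which satisfy these conditions and still fail to be curvatures. How many can there be?

For Apollonian packings, Graham, Lagarias, Mallows, Wilks and Yan \cite{GLMWY} and Fuchs and Sanden \cite{FS} conjectured that there are finitely many. Sarnak \cite{Sa} observed that the circles tangent to a fixed circle have curvatures given by a shifted binary quadratic form. Using families of these forms, Bourgain and Fuchs \cite{BF} proved that the curvatures have positive density, and Bourgain and Kontorovich \cite{BK} proved that there are $O(N^{1-\eta})$ exceptions up to $N$ for some $\eta>0$. Zhang \cite{Zh} did the same for Apollonian $3$-packings. Fuchs, Stange and Zhang \cite{FSZ} then extended the theorem to the following groups.

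\begin{defn}[\cite{FSZ}]
Let $K$ be an imaginary quadratic field. A Kleinian group $\cA<\PSL_2(K)$ is \emph{familial} if its entries have bounded denominators and it contains a principal congruence subgroup of $\PSL_2(\Z)$.
\end{defn}

Our setting is that of \cite{FSZ}. Let $\cA$ be familial, geometrically finite, of infinite covolume, and Zariski dense in the real group $\PSL_2(\C)$. Its critical exponent $\delta$ is the Hausdorff dimension of its limit set, and $\delta>1$ (see \cite[\S1]{FSZ}). Let $M,M'\in\PSL_2(K)$, suppose that $C=M'(\widehat\R)$ is tangent to $\widehat\R$, and consider the packing $M\cA C$. If $\gamma$ has bottom row $(c,d)$, the curvature of $\gamma(\widehat\R)$ is $2\Im(\bar cd)$. As in \cite[\S3]{FSZ}, we orient $C$ so that the associated binary forms are positive definite.

After a rescaling the curvatures form a set $\cK\subset\Z$. An integer is \emph{admissible} if modulo every $q$ it is congruent to an element of $\cK$. The admissible integers form a finite union of residue classes, whose density we call $c_{M,\cA,C}$.

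\begin{thm}\label{main}
For every $\eta<(\delta-1)/6$, the number of admissible integers in $[0,N]$ which do not belong to $\cK$ is $O(N^{1-\eta})$. That is, for every $\eps>0$,
\[
\#(\cK\cap[0,N])=c_{M,\cA,C}\,N+O\big(N^{(7-\delta)/6+\eps}\big).
\]
\end{thm}

The main theorem of \cite{FSZ} gives this for some $\eta>0$ depending on $M$, $\cA$ and $C$, and I know of no stronger published bound. The saving there is a small power of $N^{(\delta-\Theta)/8000}$, where $\Theta<\delta$ comes from the spectral gap of the congruence subgroups of $\cA$. In Theorem \ref{main} the exponent is a function of $\delta$ alone. The field, the level and the spectral gap affect only the implied constant. Section \ref{examples} gives numerical values.

The finiteness conjecture is now known to be false. Haag, Kertzer, Rickards and Stange \cite{HKRS} found reciprocity obstructions which remove $\gg N^{1/2}$ admissible integers from many Apollonian packings, and other packings behave similarly \cite{SSWWZ,RS}. So the best general bound one could hope for is $O(N^{1/2})$. Theorem \ref{main} does not reach it. The constant $1/6$ comes from the dependence on the levels in Lemma \ref{corr}.

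Like \cite{BK,FSZ}, we apply the circle method to a family of Sarnak's forms. We use about $A^\delta$ forms with coefficients of size $A$, so a typical integer has about $A^{\delta-1}$ representations. The aim is to save this whole factor with $A=N^{1/6}$.

On the minor arcs we combine all forms with the same shift into one theta series. Two such series are correlated by unfolding a Poincar\'e series, an idea of Selberg \cite{Se}. The norm of the Poincar\'e series is estimated with Weil's bound, as in the theory of exceptional eigenvalues \cite{DI}.

On the major arcs we use the spectral gap only for denominators up to an arbitrarily small power of $N$. For larger denominators we count points in the ambient lattice, in the spirit of \cite{SX,Ga}. This gives a saving which is at first too small. We amplify it by Linnik's device of taking a high power before applying the large sieve.

\medskip
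\noindent\textbf{Notation.} We write $\OO$ for the ring of integers of $K$, $\Delta$ for its discriminant, $\OO^*=\Delta^{-1/2}\OO$ and $\OO_p=\OO\otimes\Z_p$. The principal congruence subgroup of level $L$ in $\SL_2(\Z)$ is $\Gamma(L)$. We put $e(t)=e^{2\pi it}$, and $q\sim Q$ means $Q<q\le2Q$. A primed sum runs over reduced residues, and $\avg$ denotes a mean value. For a periodic function $f$ on $\Z$ or $\OO$ we put $\|f\|^2=\avg|f|^2$. Implied constants may depend on the packing and on $\eta,\sigma,\eps$.

\section{Families of quadratic forms}

For a row vector $x=(c,d)\in\OO^2$ put
\[
a=a(x)=2\Im(\bar cd)/\sqrt{|\Delta|}\in\Z,\qquad \Lambda_x=\Z c+\Z d.
\]
If $a\ne0$ then $[\OO:\Lambda_x]=|a|$. Also $a(x\gamma)=a(x)$ for $\gamma\in\SL_2(\Z)$.

\begin{lem}\label{reduce}
It suffices to prove the first assertion of Theorem \ref{main} for sets $\cK=H(x_0\cA)$ of the following kind. The group $\cA<\SL_2(\OO)$ projects onto a group as in the introduction, $x_0=(c_0,d_0)\in\OO^2$, and
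\[
H(x)=\alpha|c|^2+\beta a(x)
\]
with integers $\alpha>0$ and $\beta\neq0$. Moreover there is a positive integer $L$ such that:
\begin{enumerate}
\item[(i)] $L$ is divisible by $4\alpha\beta\Delta$ and by the norm of the ideal $c_0\OO+d_0\OO$;
\item[(ii)] $\Gamma(L)\subset\cA$, and the closure of $\cA$ in $\SL_2(\widehat\OO)$ is the principal congruence subgroup $\cG(L)$;
\item[(iii)] $v_p(|c_0|^2a(x_0))<v_p(L)$ for every $p\mid L$.
\end{enumerate}
\end{lem}

\begin{proof}
An integer is admissible exactly when it lies in the closure of $\cK$ in $\widehat\Z$. So the assertion passes to finite unions and is unaffected by rescaling. Lift $\cA$ to $\SL_2(K)$. The subgroup $\cA\cap\SL_2(\OO)$ has finite index \cite[Lemma 2.1]{FSZ}, and passing to finite index preserves $\delta$ and our hypotheses. We may therefore assume $\cA<\SL_2(\OO)$.

The curvature of $M\gamma C$ is $H(x_0\gamma)$, where $x_0$ is the bottom row of $M$ and $H$ is a nondegenerate Hermitian form which vanishes exactly when $-d/c\in C$. After scaling, $x_0\in\OO^2$ and $H$ is rational. By tangency $H$ has rank one on $\R^2$, so after a change of variables in $\SL_2(\Z)$ its restriction to $\R^2$ is $\alpha c^2$. Our orientation means that $\alpha>0$. A Hermitian form vanishing on $\R^2$ is a multiple of $a$, so a further scaling gives $H$ the stated shape.

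By strong approximation \cite[Theorem 8.1]{FSZ}, the closure of $\cA$ is open. Choose $L_0$ satisfying (i) such that $\Gamma(L_0)\subset\cA$ and the closure contains $\cG(L_0)$. The closure is then $\cG_0\times\prod_{p\nmid L_0}\SL_2(\OO_p)$ with $\cG_0$ compact and open. For $p\nmid L_0$ we have $H(x_0\SL_2(\OO_p))=\Z_p$. Thus $n$ is admissible if and only if it lies in the compact set $H(x_0\cG_0)\subset\prod_{p\mid L_0}\Z_p$.

The set $x_0\cG_0$ is open and $H$ is a submersion on it. Since $H$ has rank four as a quadratic form, each quadric $H=\text{const}$ is irreducible, and $|c|^2a$ does not vanish identically on it. Hence every value of $H$ on $x_0\cG_0$ is taken at a point $v$ where $|c|^2a\ne0$ at all $p\mid L_0$. Let $L$ be a large power of $L_0$, and choose $x_1\in x_0\cA$ in the $\cG(L)$-orbit of $v$ at these primes. Then $x_1$ and $\cA\cap\cG(L)$ satisfy (i)--(iii), and the values of $H$ on this orbit cover a neighbourhood of $H(v)$. Finitely many such neighbourhoods cover $H(x_0\cG_0)$.
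\end{proof}

We keep these assumptions from now on. Let $x=(c,d)\in x_0\cA$. Then $x\equiv x_0\pmod L$, so $v_p(a)<v_p(L)$ for $p\mid L$. In particular $a\neq0$. Define
\[
Z_x=\{z=cs+dt:\ (s,t)\equiv(1,0)\ (\mathrm{mod}\ L),\ \ z\notin p\OO\text{ whenever }p\mid a,\ p\nmid L\}.
\]
This set is periodic modulo $La$. It is stable under multiplication by integers which are $1$ modulo $L$ and prime to $a$. If $z\in Z_x$ also lies outside $p\OO$ for all $p\nmid La$, then $\gcd(s,t)=1$. In that case $(s,t)^T$ is the first column of some $\gamma\in\Gamma(L)$, and
\begin{equation}\label{curv}
\alpha|z|^2+\beta a=H(x\gamma)\in\cK.
\end{equation}

Let $\phi_x$ be the multiple of $\one_{Z_x}$ with mean value $\prod_{p\nmid La}(1-p^{-2})^{-1}\le2$. Then $\phi_x\ll|a|^{1+\eps}$. Put $\phi_{x,u}(z)=\phi_x(uz)$ if $(u,La)=1$, and $\phi_{x,u}=0$ otherwise. For $\Phi$ periodic on $\OO$ and $\theta\in\Q/\Z$, let
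\[
G_\Phi(\theta)=\avg_{z\in\OO}\Phi(z)e(\theta|z|^2),\qquad
B_{x,u}(\theta)=\frac{\mu(u)}{u^2}\,e(\beta a\theta)\,G_{\phi_{x,u}}(\alpha u^2\theta).
\]

\begin{lem}\label{gauss}
For $(r,q)=1$ we have $B_{x,u}(r/q)=e(\beta ar/q)\sum_\chi b_\chi\chi(r)$. Here $\chi$ runs over a set of $O(q^\eps)$ characters modulo $q$ which does not depend on $u$, each conductor $f_\chi$ divides $2L^2a$, and
\[
b_\chi\ll q^{-1+\eps}f_\chi^{1/2}\lambda_u(q),\qquad\lambda_u(q):=(q,u^2)/u^2.
\]
Moreover $\sum_{u\ge1}\lambda_u(q)\ll q^\eps$.
\end{lem}

\begin{proof}
Assume $(u,La)=1$. The denominator of $\alpha u^2r/q$ is $q_u:=q/(q,\alpha u^2)$. Up to the mean value of $\phi_x$, the Gauss sum is a product over $p^j\,\|\,q_u$ of local averages of $e(kr|z|^2/p^j)$, where $k$ is a unit independent of $r$.

If $p\nmid La$, the local factor is $\pm p^{-j}$, independently of $r$.

If $p\mid a$ and $p\nmid L$, the image of $\Lambda_x$ in $\OO/p\OO$ is a line which generates the unit ideal. So $|z|^2$ lies in a single square class of $\Z_p^\times$, and it is uniformly distributed there by invariance under scalars. The factor is therefore $0$ for $j\ge2$. For $j=1$ it is $(\omega\sqrt p\,(\frac rp)-1)/(p-1)$ with a constant $|\omega|=1$.

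If $p\mid L$, then $v_p(|z|^2)<v_p(L)$ by (iii), and the law of $|z|^2$ is invariant under multiplication by $1+2L\Z_p$. The factor vanishes unless $p^j\mid2L^2$, and then it is a bounded combination of characters modulo $p^j$.

Multiplying these factors gives the first claim. For the second, use $(q,u^2)\le(q,u)^2$ and sum according to the value of $(q,u)$.
\end{proof}

\section{Setup of the circle method}

Fix $0<\eta<(\delta-1)/6$ and choose $\sigma$ with $6\eta<\sigma<\delta-1$. Note that $\sigma<1$. Let $N$ be large and put
\[
\boxed{A=N^{1/6},\qquad U=A^\sigma,\qquad\rho=\sigma/6-\eta>0.}
\]
Our family of forms is indexed by the following random vector, constructed in Section \ref{prelim}.

\begin{prop}\label{random}
There are a constant $0<\kappa<\sigma/24$ and, for each large $N$, a random vector $x\in x_0\cA$ with $|x|^2\ll A$ such that, uniformly in $v$, $k$ and $g$:
\begin{enumerate}
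\item $\Pr(x=v)\ll A^{-1-\sigma}$ and $\Pr(a=k)\ll A^{-\sigma+\eps}$;
\item $\Pr(g\mid a)\ll g^{-\sigma+\eps}$;
\item $\Pr(a\equiv k\bmod g)\ll g^{-\sigma/4+\eps}$ for $g\le A^4$;
\item for $q\le N^\kappa$, the law of $\pm x$ modulo $q$ is within $O(N^{-4\kappa})$ in total variation of that of $\pm x_0\gamma$, where $\gamma$ is Haar distributed in $\cG(L)$.
\end{enumerate}
\end{prop}

Writing $\E$ for the expectation over $x$, define
\[
R_u(n)=\E\sum_{z\in\OO}\phi_{x,u}(z)\one\{\alpha u^2|z|^2+\beta a=n\},\qquad R(n)=\sum_{u\ge1}\mu(u)R_u(n).
\]
By M\"obius inversion and \eqref{curv}, $R(n)=0$ unless $n\in\cK$.

A planar lattice $\Lambda$ with shortest nonzero vector of length $\lambda$ satisfies
\begin{equation}\label{lattice}
\#\{z\in\Lambda:0<|z|\le t\}\ll t^2/\operatorname{covol}(\Lambda)+t/\lambda.
\end{equation}
Since $\phi_{x,u}$ is supported on $\Lambda_x\setminus\{0\}$, it follows that
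\begin{equation}\label{tail}
\sum_{n\le2N}\sum_{u>U}R_u(n)\ll N^\eps\sum_{U<u\ll\sqrt N}\Big(\frac N{u^2}+\frac{A\sqrt N}u\Big)\ll N^{1+\eps}A^{-\sigma}.
\end{equation}

Our major arcs are cut out by the Ford discs. For periodic $\Phi$ and $\tau=\xi+iy$ in the upper half-plane $\mathbb H$, let $\Theta_\Phi(\tau)=\sum_z\Phi(z)e(|z|^2\tau)$. Put
\[
\Theta^\sharp_\Phi(\tau)=\frac{i\,G_\Phi(r/q)}{\sqrt{|\Delta|}\,(\tau-r/q)}\qquad\text{if }|q\tau-r|^2<y,\quad(r,q)=1,\ q\ge1.
\]
Put $\Theta_\Phi^\sharp=\Phi(0)$ if $y>1$, and $\Theta_\Phi^\sharp=0$ elsewhere. Let $\Theta^\flat_\Phi=\Theta_\Phi-\Theta^\sharp_\Phi$.

For $u\le U$ and $0<|k|\ll A$, set
\[
\Phi_{k,u}=\E\big[\one\{a=k\}\phi_{x,u}\big],\qquad X_u=N/(\alpha u^2).
\]
Then $R_u=R_u^\sharp+R_u^\flat$, where for $*\in\{\sharp,\flat\}$
\begin{equation}\label{split}
R_u^*(n)=\sum_{k:\ \alpha u^2\mid n-\beta k}\frac1{\log2}\int_{1/X_u}^{2/X_u}\!\int_0^1\Theta^*_{\Phi_{k,u}}(\tau)\,e\Big(-\frac{n-\beta k}{\alpha u^2}\tau\Big)\frac{d\xi\,dy}y.
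\end{equation}
The main term is $\cM=\sum_{u\le U}\mu(u)R_u^\sharp$. The next two theorems are proved in Sections \ref{majorsec} and \ref{minorsec}.

\begin{thm}\label{major}
If $\cE\subset[N,2N]$ is a set of at least $N^{1-\eta}$ admissible integers, then $|\avg_{n\in\cE}\cM(n)|\gg N^{-\eps}$ for large $N$.
\end{thm}

\begin{thm}\label{minor}
For $u\le U$ we have $\sum_{N\le n\le2N}|R_u^\flat(n)|^2\ll N^{1+\eps}u^{-2}A^{-\sigma}$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\cE$ be the set of admissible integers in $[N,2N]\setminus\cK$, and suppose $\#\cE\ge N^{1-\eta}$. Then
\begin{equation}\label{size}
NA^{-\sigma}/\#\cE\le N^{-\rho}.
\end{equation}
By \eqref{tail}, Theorem \ref{minor} and Cauchy--Schwarz, $\avg_\cE|R-\cM|\ll N^{-\rho/2+\eps}$. Since $R$ vanishes on $\cE$, this contradicts Theorem \ref{major} for large $N$. So $\#\cE<N^{1-\eta}$, and summing over dyadic intervals finishes the proof.
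\end{proof}

\section{Preliminary lemmata}\label{prelim}

We first find a free subsemigroup of $\cA$ of nearly full growth, by an argument like that of Bishop and Jones \cite{BJ}. Matrices act on $\PP^1(\C)$ on the right, $\|\gamma\|$ is the operator norm, and the distance between $[v]$ and $[v']$ is $|\det(v,v')|/(|v||v'|)$.

\begin{lem}\label{free}
Let $0<\delta'<\delta$. There are $T>1$, a finite set $S\subset\cA$, a vector $x_1\in x_0\cA$ and a disc $\cD\ni[x_1]$ such that $\#S\ge T^{\delta'}$, each $\gamma\in S$ has $\|\gamma\|^2\le T$, and the sets $\cD\gamma$ $(\gamma\in S)$ are disjoint subsets of $\cD$.
\end{lem}

\begin{proof}
Take disjoint closed discs $\cD,\cD'$ centred at rational points. Any point is moved into the interior of either disc by a power of a parabolic element of $\Gamma(L)$. This provides $x_1$. By compactness it also provides $r>0$ and a finite set $F\subset\Gamma(L)$ such that every ball of radius $r$ is mapped into $\cD$ by one element of $F$, and into $\cD'$ by another.

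Let $\gamma\in\cA$ have large norm. For $[v]$ outside a certain ball of radius $r$ we have $|v\gamma|\asymp\|\gamma\||v|$. So $\gamma$ maps the complement of that ball to a set of diameter $O(\|\gamma\|^{-2})$. Hence for suitable $f,f'\in F$ the element $\tilde\gamma=f^{-1}\gamma f'$ maps $\cD$ into itself, and $|v\tilde\gamma|\asymp\|\gamma\||v|$ for $[v]\in\cD$.

Fix $\delta''\in(\delta',\delta)$. By the definition of $\delta$, there are arbitrarily large $T$ for which at least $T^{\delta''}$ elements satisfy $\|\gamma\|^2\sim T$. Suppose two of these have $\cD\tilde\gamma_1\cap\cD\tilde\gamma_2\ne\emptyset$. Choose unit vectors $v_1,v_2,w$ with $[v_i]\in\cD$ and $[v_i\tilde\gamma_i]=[w]$. In unitary bases beginning with $v_i$ and $w$, the matrix of $\tilde\gamma_i$ is $\left(\begin{smallmatrix}t_i&0\\ b_i&1/t_i\end{smallmatrix}\right)$, with $|t_i|\asymp\sqrt T$ and $b_i\ll\sqrt T$. So $\tilde\gamma_1\tilde\gamma_2^{-1}$ is bounded.

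By discreteness, each image therefore meets $O(1)$ others. We can thus select $\gg T^{\delta''}$ elements $\tilde\gamma$ with disjoint images. Taking $T$ large and multiplying it by a constant proves the lemma.
\end{proof}

\begin{lem}\label{count}
Let $H_1\neq0$ be a Hermitian form, integer valued on $\OO^2$, with coefficients $\ll B^{O(1)}$. For any $k$, there are $O(B^{1+\eps})$ vectors $v\in\OO^2$ with $|v|^2\ll B$ and $H_1(v)=k$.
\end{lem}

\begin{proof}
Write $H_1(c,d)=h_1|c|^2+h_2|d|^2+\tr(w\bar cd)$ with $h_i\in\Z$ and $w\in\OO^*$. If $h_1\ne0$, each of the $O(B)$ choices of $d$ determines $|h_1c+wd|^2$, which leaves $O(B^\eps)$ choices of $c$. The case $h_2\neq0$ is symmetric. Otherwise $\bar cd$ lies on a fixed line, so it takes $O(B)$ values. A nonzero value has $O(B^\eps)$ factorizations, and zero has $O(B)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{random}]
Choose $\delta'<\delta$ and $0<\eps_0<1$ with $\delta'(1-\eps_0)=1+\sigma$, and apply Lemma \ref{free}. Let $J$ be maximal with $T^J\le A^{1-\eps_0}$. Put
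\[
x=x_1\gamma_1\cdots\gamma_J\gamma_*,
\]
with independent factors. Each $\gamma_i$ is uniform in $S$. The factor $\gamma_*$ is a lazy random walk on $\cA$ with $\lfloor\eps_1\log N\rfloor$ steps, where $\eps_1>0$ is so small that $\|\gamma_*\|^2\le A^{\eps_0}$. Thus $|x|^2\ll A$.

By \cite[Theorem 1.3]{FSZ}, $\cA$ has a finite symmetric generating set for which the Cayley graphs of its images in $\SL_2(\OO/q\OO)/\{\pm1\}$, $q\geq1$, are expanders. We use this set for the walk. Then $\pm\gamma_*$ is uniform modulo $q$ up to an error $O(q^3N^{-\eps_2})$ for some $\eps_2>0$. This gives (4) for small $\kappa$.

For $1\le B\ll A$, let $j\le J$ be maximal with $T^j\le B$. Write $x=x'\gamma'$ with $x'=x_1\gamma_1\cdots\gamma_j$. Then $x'$ and $\gamma'$ are independent, and distinct words give distinct points $[x']$. Since $T^j\gg B^{1-\eps_0}$,
\begin{equation}\label{scale}
|x'|^2\ll B,\qquad\max_v\Pr([x']=[v])\ll B^{-1-\sigma}.
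\end{equation}
Taking $B=A$ gives the first half of (1), and Lemma \ref{count} then gives the second. In the rest of the proof we condition on $\gamma'$.

For (2) we may assume that $g$ is large and $g\ll A$. Put $g'=g/(g,L)$, and take for $B$ a small constant multiple of $g$, so that $|x'|^2<g'$. Suppose $g\mid a$. The first elementary divisor of $\Lambda_x\subset\OO$ divides $L$ by (i), so $g'$ divides the second. Hence $cs+dt\in g'\OO$ for some $(s:t)\in\PP^1(\Z/g'\Z)$. If two values of $x$ share $(s:t)$, their determinant lies in $g'\OO$. It equals the determinant of the corresponding vectors $x'$, which has absolute value less than $g'$, so it vanishes. Thus $g\mid a$ allows only $O(g^{1+\eps})$ points $[x']$, and \eqref{scale} gives (2).

For (3), let $g\ge2$ and $B=g^{1/4}$. The Hermitian forms which are integer valued on $\OO^2$ make up a lattice of rank four. The form $H_0(v)=a(v\gamma')$ is primitive in it, since it takes the value $1$. By Dirichlet's theorem there is $1\le t<g$ with $tH_0\equiv H_1\pmod g$, where $H_1$ has coefficients $O(g^{3/4})$. Primitivity gives $H_1\ne0$. As $H_1(x')\ll g$, the congruence $a\equiv k\pmod g$ confines $H_1(x')$ to $O(1)$ values. Lemma \ref{count} and \eqref{scale} now give (3).
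\end{proof}

\section{Major arc analysis}\label{majorsec}

In \eqref{split}, write $\tau=\theta'+\alpha u^2\zeta$ in the Ford disc at $\theta'\in\Q/\Z$, and use
\[
\one\{\alpha u^2\mid m\}\,e\Big(-\frac{m\theta'}{\alpha u^2}\Big)=\frac1{\alpha u^2}\sum_{\theta\in\Q/\Z:\ \alpha u^2\theta=\theta'}e(-m\theta).
\]
With $\zeta=\xi+iy$ and $q_u=q/(q,\alpha u^2)$, this gives
\begin{equation}\label{Mint}
\cM(n)=\frac1{\alpha\sqrt{|\Delta|}\log2}\int_{1/N}^{2/N}\!\int_{-1}^1\frac{i\,e(-n\zeta)}\zeta\sum_{q}K_q(n)\,\frac{d\xi\,dy}y,
\end{equation}
where $K_q=\sum_{u\le U}K_{q,u}$ and
\[
K_{q,u}(n)=\one\{\alpha u^2q_u^2|\zeta|^2<y\}\sideset{}{'}\sum_{r\bmod q}e(-nr/q)\,\E\big[B_{x,u}(r/q)e(\beta a\zeta)\big].
\]
The indicator forces $q_u^2<X_u$, so only $q\le N$ occur. The factors $e(-n\zeta)$ and $e(\beta a\zeta)$ are bounded, and $d\xi\,dy/(|\zeta|y)$ has total mass $O(\log N)$. Theorem \ref{major} therefore follows from Lemma \ref{small} and Proposition \ref{large} below.

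\subsection{The singular series}

\begin{lem}\label{small}
For admissible $n\in[N,2N]$, the terms $q\le N^\kappa$ in \eqref{Mint} contribute
\[
\frac{2\pi}{\alpha\sqrt{|\Delta|}}\,\fS(n)+O(N^{-\kappa+\eps}),
\]
where $\fS(n)$ is positive and $\fS(n)\gg N^{-\eps}$.
\end{lem}

\begin{proof}
The integral of $i\zeta^{-1}e(-(n-\beta a)\zeta)$ over $\xi\in\R$ is $2\pi$. The indicator truncates it at $|\xi|\asymp1/(uq_u\sqrt N)$, which costs $O(uq/\sqrt N)$ by partial integration. Since $|B_{x,u}|\le2u^{-2}$ and $U\ge N^{4\kappa}$, we may remove this truncation and extend the sum to all $u$, with total error $O(N^{-\kappa})$.

By M\"obius inversion, $\sum_uB_{x,u}(\theta)$ is the expectation of $e(\theta(\alpha|z|^2+\beta a))$ for $z=cs+dt$. Here $(s,t)\in\widehat\Z^2$ is Haar distributed, subject to $(s,t)\equiv(1,0)\pmod L$ and to $z\notin p\OO_p$ for all $p\nmid L$. For $\theta=r/q$ this expectation depends only on $\pm x$ modulo $q$. By Proposition \ref{random}(4) we may replace $x$ by $x_0\gamma$ with $\gamma$ Haar distributed in $\cG(L)$, at a total cost $O(N^{-2\kappa})$. The law of $\alpha|z|^2+\beta a$ is then a product measure $\nu=\prod\nu_p$ on $\widehat\Z$. We are left with $2\pi/(\alpha\sqrt{|\Delta|})$ times the sum over $q\le N^\kappa$ of
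\[
\fS_q(n)=\sideset{}{'}\sum_{r\bmod q}\int e\big(r(m-n)/q\big)\,d\nu(m),
\]
which is multiplicative in $q$.

Let $p\mid L$. Then $(s,t)^T$ is the first column of a Haar element of the closure of $\Gamma(L)$, which can be absorbed into $\gamma$. So $\nu_p$ is the image of Haar measure under the submersion $\gamma\mapsto H(x_0\gamma)$. It has a locally constant density, positive on the image. Hence $\fS_{p^j}=0$ for large $j$, and $\sum_j\fS_{p^j}(n)\gg1$ for admissible $n$.

Let $p\nmid L$. Now $x$ is uniform among the unimodular vectors of $\OO_p^2$, and $p\mid a$ has probability $O(1/p)$ and less than $1$. If $p\mid a$, then $|z|^2$ is uniform on a square class of units. If $p\nmid a$, then $z$ is uniform on $\OO_p\setminus p\OO_p$. By Hensel's lemma $|z|^2$ then has constant density on each class modulo $p$, and each nonzero class has probability $1/(p+(\frac\Delta p))$. Therefore $\fS_{p^j}=0$ for $j\ge2$, and
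\[
0<\nu_p(p\Z_p)=1/p+O(1/p^2),\qquad\nu_p(p\Z_p)<1.
\]
Multiplying $x$ by units of $\OO_p$ shows that $\nu_p$ is invariant under $\Z_p^\times$. So $1+\fS_p(n)=p\,\nu_p(n+p\Z_p)$ is positive, and $\fS_p(n)\ll(p,n)/p^2$.

It follows that $\fS(n)=\sum_q\fS_q(n)\gg N^{-\eps}$, and that the terms $q>N^\kappa$ contribute $O(N^{-\kappa+\eps})$.
\end{proof}

\subsection{Larger denominators}
Fix $\zeta$ as in \eqref{Mint}. All bounds below are uniform in $\zeta$.

\begin{lem}\label{Kq}
Let $1\le Q\le N$, $n\in[N,2N]$, $g\le A^4$ and $u\le U$. Then
\begin{align}
\sum_{q\sim Q,\ g\mid q}|K_q(n)|&\ll N^\eps g^{-\sigma/12},\label{K1}\\
\sum_{q\sim Q}\|K_q\|^2&\ll N^\eps(Q^{-\sigma}+A^{-\sigma}),\label{K2}\\
\sum_{q\sim Q}\|K_{q,u}\|^2&\ll N^\eps(Q^{-\sigma}+u^{-2}A^{-\sigma}).\label{K3}
\end{align}
\end{lem}

\begin{proof}
If $\chi$ modulo $q$ has conductor $f$, and $t=(q,m)$, then \cite[\S9.2]{MV}
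\begin{equation}\label{GS}
\Big|\sum_{r\bmod q}\chi(r)e(rm/q)\Big|\le t\sqrt f\;\one\{ft\mid q\}.
\end{equation}
We also use that $\sum_{q\le2N}(q,Y)/q\ll N^\eps$ for $0<|Y|\le N^{O(1)}$.

Put $Y=a(n-\beta a)\neq0$. Lemma \ref{gauss} and \eqref{GS} give $K_q(n)\ll N^\eps\,\E(q,Y)/q$, because $ft$ divides both $q$ and $2L^2Y$. So the sum in \eqref{K1} is $\ll N^\eps\,\E(g,Y)/g$. We have $(g,Y)\le g^{2/3}$ unless $(g,a)$ or $(g,n-\beta a)$ exceeds $g^{1/3}$. By Proposition \ref{random}(3), this has probability $O(g^{-\sigma/12+\eps})$. This proves \eqref{K1}.

For the other two bounds, apply Parseval's identity and expand the square using an independent copy $\tilde x$ of $x$. Write $\tilde a=a(\tilde x)$.

The event $a=\tilde a$ has probability $O(A^{-\sigma+\eps})$. On it we bound the sum over $r$ trivially by $N^\eps\lambda^2(q,a)/q$, where $\lambda=1$ in \eqref{K2} and $\lambda=\lambda_u(q)$ in \eqref{K3}. In the latter case $(u,a)=1$, so $\lambda^2(q,a)\le u^{-2}(q,u^2a)$. Summing over $q$ gives the second terms in \eqref{K2} and \eqref{K3}.

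Suppose $a\ne\tilde a$. Take a pair of characters from Lemma \ref{gauss}, with conductors $f,\tilde f$, and let $f'$ be the conductor of their quotient. Checking at each prime shows that $f\tilde f\le f'(f,\tilde f)^2$. Put $t=(q,\beta(a-\tilde a))$. By \eqref{GS}, the sum over $r$ for this pair vanishes unless $f't\mid q$. In that case it is
\[
\ll N^\eps q^{-2}f't\,(f,\tilde f)\ll N^\eps q^{-2}\big(q,a\tilde a(a-\tilde a)\big)\,(q,a,\tilde a).
\]
The sum over $q\sim Q$ is thus
\[
\ll\frac{N^\eps}Q\sum_{g\mid a,\ g\le2Q}g\,\one\{g\mid\tilde a\}.
\]
By Proposition \ref{random}(2), its expectation over $\tilde x$ is $O(N^\eps Q^{-\sigma})$.
\end{proof}

For small $Q$, the saving $Q^{-\sigma}$ in \eqref{K2} is much less than the $A^{-\sigma}$ we need. The pointwise bound \eqref{K1} lets us raise it to a power.

\begin{prop}\label{large}
Put $\cM_Q=\sum_{q\sim Q}K_q$. There is $\vartheta>0$ such that $\avg_{n\in\cE}|\cM_Q(n)|\ll N^{-\vartheta}$ whenever $N^\kappa\le Q\le N$, $\cE\subset[N,2N]$ and $\#\cE\ge N^{1-\eta}$.
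\end{prop}

\begin{proof}
We use the large sieve in the following form: a trigonometric polynomial $f$ whose frequencies are $\gg1/N$ apart modulo $1$ satisfies $\sum_{N\le n\le2N}|f(n)|^2\ll N\|f\|^2$.

First let $Q>\sqrt N$. For fixed $u$, each frequency $\theta$ of $\sum_qK_{q,u}$ is such that $\alpha u^2\theta$ has denominator less than $\sqrt{X_u}$. So these frequencies are at least $1/(\alpha u^2X_u)=1/N$ apart. By \eqref{K3} and the triangle inequality,
\[
\Big(\sum_{N\le n\le2N}|\cM_Q(n)|^2\Big)^{1/2}\ll N^{1/2+\eps}\big(UQ^{-\sigma/2}+A^{-\sigma/2}\big)\ll N^{1/2+\eps}A^{-\sigma/2},
\]
since $Q>A^3$. By \eqref{size} this suffices.

Now let $Q\le\sqrt N$, and let $k$ be maximal with $Q^k\le\sqrt N$. Then $1\le k\le1/\kappa$ and $Q^k>N^{1/4}>A$. Put $W=N^{\rho/(4k^2)}$. Expand $\cM_Q^k$ as a sum of products $K_{q_1}\cdots K_{q_k}$, and let $V$ be the sum of those with $(q_i,q_j)\le W$ for all $i\ne j$. By \eqref{K1},
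\[
\sum_{q_1\sim Q}|K_{q_1}(n)|\sum_{g\mid q_1,\ g>W}\ \sum_{q_2\sim Q,\ g\mid q_2}|K_{q_2}(n)|\ll N^\eps W^{-\sigma/12}.
\]
Using \eqref{K1} with $g=1$ for the other factors, we obtain
\begin{equation}\label{power}
\cM_Q(n)^k=V(n)+O(N^\eps W^{-\sigma/12})\qquad(N\le n\le2N).
\end{equation}

For a product occurring in $V$, the image of $\Z$ in $\prod\Z/q_i\Z$ has index at most $\prod_{i<j}(q_i,q_j)\le W^{k^2}$. Hence
\[
\|K_{q_1}\cdots K_{q_k}\|^2\le W^{k^2}\prod_i\|K_{q_i}\|^2.
\]
A frequency of this product is a sum of reduced fractions $r_i/q_i$, so it has denominator $s\ll\sqrt N$. Each $q_i$ divides the least common multiple of $s$ and the other $q_j$, and therefore $q_i/(q_i,s)\le W^k$. It follows that a given frequency occurs in $O(N^\eps W^{k^2})$ of the products. By Cauchy--Schwarz and \eqref{K2},
\[
\|V\|^2\ll N^\eps W^{2k^2}(Q^{-\sigma}+A^{-\sigma})^k\ll N^\eps W^{2k^2}A^{-\sigma}.
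\]
The large sieve and \eqref{size} give $\avg_\cE|V|\ll N^{-\rho/4+\eps}$. As $k$ is bounded, \eqref{power} and H\"older's inequality complete the proof.
\end{proof}

\section{Minor arcs}\label{minorsec}

Fix a character $\psi$ modulo $L$. For $0<|k|\ll A$, say that $\Phi$ has \emph{type $k$} if it is periodic modulo $Lk$ and $\Phi(tz)=\psi(t)\Phi(z)$ for all integers $t$ prime to $Lk$. Put $\ell_k=|\Delta|L^2k^2$.

By the transformation law for congruent theta series \cite[Chapter 10]{Iw}, $\Theta_\Phi$ is then a modular form of weight one on $\Gamma_0(\ell_k)$ with character $(\frac\Delta\cdot)\psi$. Formula \eqref{poisson} below shows that $\Theta^\flat_\Phi$ is obtained by removing the constant term in each horoball of height greater than $1$. So it obeys the same transformation law, and $F_\Phi(\tau)=y|\Theta_\Phi^\flat(\tau)|^2$ is invariant under $\Gamma_0(\ell_k)$.

\subsection{Lemmata for minor arcs}

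\begin{lem}\label{const}
Let $\Phi$ have type $k$. Write $q=q_1q_2$, where $q_2$ is the largest divisor of $q$ prime to $\ell_k$. Then
\[
\sideset{}{'}\sum_{r\bmod q}|G_\Phi(r/q)|^2\ll q^\eps q_2^{-1}\|\Phi\|^2.
\]
\end{lem}

\begin{proof}
By the Chinese remainder theorem, $|G_\Phi(r_1/q_1+r_2/q_2)|=|G_\Phi(r_1/q_1)|/q_2$ for reduced $r_2$. The solutions of $|z|^2\equiv m\pmod{q_1}$ have density $O(q_1^{-1+\eps})$. By Parseval and Cauchy--Schwarz,
\[
\sum_{r_1\bmod q_1}|G_\Phi(r_1/q_1)|^2=q_1\sum_{m\bmod q_1}\Big|\avg_z\Phi(z)\one\{|z|^2\equiv m\}\Big|^2\ll q_1^\eps\|\Phi\|^2.\qedhere
\]
\end{proof}

For $q\le N$ the factor $q_1$ takes only $O(N^\eps)$ values, since all its prime factors divide $\ell_k$.

\begin{lem}\label{cusp}
Let $\Phi$ have type $k$. For $\tau=\xi+iy$ in the standard fundamental domain of $\SL_2(\Z)$,
\[
\avg_{\gamma\in\Gamma_0(\ell_k)\backslash\SL_2(\Z)}F_\Phi(\gamma\tau)\ll N^\eps y^{1/2}e^{-y/\ell_k}\|\Phi\|^2.
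\]
\end{lem}

\begin{proof}
Write $D=L|k|$ and $\ell=\ell_k$. For $\gamma=\left(\begin{smallmatrix}r&*\\q&q'\end{smallmatrix}\right)$ with $q\ge1$, Poisson summation gives
\begin{equation}\label{poisson}
\Theta_\Phi(\gamma\tau)=\frac{q\tau+q'}{i\sqrt{|\Delta|}}\sum_{w\in K}b_r(w)\,e\big(|w|^2(\tau+q'/q)\big),
\end{equation}
where
\[
b_r(w)=q\avg_{z\in\OO}\Phi(z)\,e\Big(\frac{r|z|^2+\tr(z\bar w)}q\Big).
\]
For $y>1$, passing to $\Theta^\flat_\Phi$ deletes the term $w=0$.

The cosets correspond to the points $(q:q')$ of $\PP^1(\Z/\ell\Z)$, and a positive proportion of all pairs modulo $\ell$ are unimodular. By positivity it is enough to bound the average over $1\le q\le\ell$ of the average over $q'$ modulo $q\ell$ with $(q',q)=1$.

By Lemma \ref{const}, $\avg_r|b_r(0)|^2\ll N^\eps q_1\|\Phi\|^2$, and $\avg_{q\le\ell}q_1\ll N^\eps$. This disposes of the term $w=0$ when $y\le1$.

Now fix $q$. Put $g=(q,D)$ and $m(w)=\avg_r|b_r(w)|^2$, where $r$ runs over the reduced residues modulo $q$. We need four facts.
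\begin{itemize}
\item Translating $z$ by $qD\OO$ shows that $b_r$ is supported on $D^{-1}\OO^*$, where $|w|^2\in\ell^{-1}\Z$.
\item Translating $z$ by $D\OO$ shows that $|b_r|$ is periodic modulo $rD\OO$. It is also periodic modulo $q\OO^*$, and hence modulo $g\OO$.
\item Parseval gives $\sum_{w\bmod q\OO^*}|b_r(w)|^2=q^2\|\Phi\|^2$. Therefore $\sum_{w\bmod g\OO}m(w)=|\Delta|g^2\|\Phi\|^2$.
\item If $t\bar t\equiv1\pmod{qD}$, substituting $\bar tz$ for $z$ gives $|b_r(tw)|=|b_{r\bar t^2}(w)|$. So $m(tw)=m(w)$.
\end{itemize}
Thus $m$ is a function on $D^{-1}\OO^*/g\OO$ which is constant on the generators of each cyclic subgroup. A cyclic subgroup of order $o$ has $\gg oN^{-\eps}$ generators. Its preimage is a lattice of covolume $\asymp g^2/o$ contained in $(g/o)\OO$. By \eqref{lattice}, this lattice has $\ll o(t^2/g^2+t/g)$ nonzero points of length at most $t$. Summing over the cyclic subgroups, we get for all $t>0$
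\begin{equation}\label{ball}
\sum_{0<|w|\le t}m(w)\ll N^\eps(t^2+gt)\|\Phi\|^2.
\end{equation}

Square the sum over $w\neq0$ in \eqref{poisson}, and average over $q'$ in a fixed class modulo $q$. Only pairs $w,w'$ with $|w|^2\equiv|w'|^2\pmod1$ survive. By the divisor bound, the sum of $e^{-2\pi|w|^2y}$ over each such class of $w$ is $O(N^\eps)$. By Cauchy--Schwarz and \eqref{ball}, the terms $w\neq0$ therefore contribute
\[
\ll N^\eps y\sum_{w\ne0}m(w)e^{-2\pi|w|^2y}\ll N^\eps g\,y^{1/2}e^{-y/\ell}\|\Phi\|^2,
\]
where we used $|w|^2\ge1/\ell$. Finally, $\avg_{q\le\ell}(q,D)\ll N^\eps$.
\end{proof}

\begin{lem}\label{corr}
Let $\Phi,\Phi'$ have types $k,k'$, and let $\ell$ be the least common multiple of $\ell_k$ and $\ell_{k'}$. Let $2\le X\le N$, let $h$ be an integer with $0<|h|\le N$, and let $V\ll1$ be supported on $[1/X,2/X]$. Then
\[
\int_0^\infty\!\!\int_0^1\Theta^\flat_\Phi\overline{\Theta^\flat_{\Phi'}}\,e(h\xi)V(y)\frac{d\xi\,dy}y
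\ll N^\eps X^{1/2}\Big(|kk'|+(k,k')(h,\ell)^{1/4}X^{1/4}\Big)\|\Phi\|\|\Phi'\|.
\]
\end{lem}

\begin{proof}
The function $\Psi=y\Theta^\flat_\Phi\overline{\Theta^\flat_{\Phi'}}$ is invariant under $\Gamma_0(\ell)$. By unfolding, the integral equals $\int_{\Gamma_0(\ell)\backslash\mathbb H}\Psi P\,d\xi\,dy/y^2$, where
\[
P(\tau)=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma_0(\ell)}V(\Im\gamma\tau)\,e(h\Re\gamma\tau).
\]
We bound the two $L^2$ norms.

A coset of $\Gamma_0(\ell)$ is determined by the cosets of $\Gamma_0(\ell_k)$ and $\Gamma_0(\ell_{k'})$ containing it. So the sum of $|\Psi(\gamma\tau)|^2=F_\Phi(\gamma\tau)F_{\Phi'}(\gamma\tau)$ over the cosets of $\Gamma_0(\ell)$ is at most the product of the two separate sums. Lemma \ref{cusp} gives
\[
\|\Psi\|_{L^2}^2\ll N^\eps\ell_k\ell_{k'}\|\Phi\|^2\|\Phi'\|^2\int_{1/2}^\infty e^{-y/\ell_k}\frac{dy}y\ll N^{2\eps}(kk')^2\|\Phi\|^2\|\Phi'\|^2.
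\]

Next unfold one factor in $\|P\|^2_{L^2}$. The identity coset contributes $O(X)$. The cosets with lower left entry $q>0$, where $\ell\mid q$, contribute the Kloosterman sum $S(h,h;q)$ times
\[
\int_0^\infty\!\!\int_\R V\Big(\frac y{q^2|\tau|^2}\Big)\overline{V(y)}\,e\Big(-h\xi-h\Re\frac1{q^2\tau}\Big)\frac{d\xi\,dy}{y^2}.
\]
On the support $q^2|\tau|^2\le2$. So this integral is $O(X/q)$, and it vanishes for $q>2X$. Weil's bound $S(h,h;q)\ll(h,q)^{1/2}q^{1/2+\eps}$ yields
\[
\|P\|^2_{L^2}\ll N^\eps X\big(1+(h,\ell)^{1/2}X^{1/2}/\ell\big).
\]
Since $\ell\asymp(kk')^2/(k,k')^2$, the lemma follows by Cauchy--Schwarz.
\end{proof}

\subsection{Proof of Theorem \ref{minor}}
We may assume $(u,L)=1$, and only $k$ prime to $u$ occur. Write $X=X_u\asymp A^6/u^2$, so that $X\gg A^4$.

We first show that
\begin{equation}\label{norms}
\sum_k\|\Phi_{k,u}\|^2\ll N^\eps A^{-\sigma}.
\end{equation}
Fix $k$ and $z$, and consider the $x$ with $a(x)=k$ and $z\in Z_x$. The largest rational integer dividing both $z$ and $k$ divides $L$. Hence $\Z z+k\OO$ has index at most $L$ in $\Lambda_x$, which leaves $O(1)$ possibilities for $\Lambda_x$. The bases of a given such lattice, with given orientation and $|x|^2\ll A$, correspond to elements $\gamma\in\SL_2(\Z)$ for which $\gamma i$ lies in a hyperbolic disc of area $O(A/|k|)$. There are $O(A/|k|)$ of them. By Proposition \ref{random}(1),
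\[
0\le\Phi_{k,u}\ll N^\eps|k|\cdot\frac A{|k|}\cdot A^{-1-\sigma}=N^\eps A^{-\sigma}.
\]
The mean values of the $\Phi_{k,u}$ add up to at most $2$, and \eqref{norms} follows.

The group $(\Z/Lk\Z)^\times$ acts on $\Phi_{k,u}$ through $(\Z/L\Z)^\times$. So $\Phi_{k,u}$ is an orthogonal sum of functions of type $k$, one for each $\psi$ modulo $L$. It suffices to treat a single $\psi$. Call the corresponding components $\Phi_k$, and keep the notation $R_u^\flat$ for their contribution.

Fix $0\le n_0<\alpha u^2$ and consider $n=n_0+\alpha u^2j$. The $k$ which occur in \eqref{split} are those with $\beta k=n_0+\alpha u^2s_k$ for some $s_k\in\Z$. Let $I$ be the set of these $k$. Since $jy\ll1$ in \eqref{split}, Cauchy--Schwarz in $y$ and Bessel's inequality in $\xi$ give
\begin{equation}\label{bessel}
\sum_{\substack{N\le n\le2N\\ n\equiv n_0\ (\alpha u^2)}}|R^\flat_u(n)|^2\ll\int_{1/X}^{2/X}\!\int_0^1\Big|\sum_{k\in I}\Theta^\flat_{\Phi_k}(\tau)e(s_k\tau)\Big|^2\frac{d\xi\,dy}y.
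\end{equation}
Here $s_ky\ll1$. We expand the square.

For the diagonal terms, Parseval and the divisor bound give $\int_0^1|\Theta_{\Phi_k}|^2d\xi\ll N^\eps X\|\Phi_k\|^2$, because the period $L|k|$ is $O(\sqrt X)$. By Lemma \ref{const}, we also have
\[
\int_0^1|\Theta^\sharp_{\Phi_k}|^2d\xi\ll X\sum_{q\le\sqrt X}\ \sideset{}{'}\sum_{r\bmod q}|G_{\Phi_k}(r/q)|^2\ll N^\eps X\|\Phi_k\|^2.
\]

For $k\ne k'$ we apply Lemma \ref{corr} with $h=s_k-s_{k'}$, and with $V(y)=e^{-2\pi(s_k+s_{k'})y}$ on $[1/X,2/X]$. Put $g=(k,k')$. Since $h$ divides $\beta(k-k')$, we have $(h,\ell)\ll g^2$. So this term is
\[
\ll N^\eps X^{1/2}\big(A^2+g^{3/2}X^{1/4}\big)\big(\|\Phi_k\|^2+\|\Phi_{k'}\|^2\big).
\]
Now $gu^2$ divides $k-k'$. For fixed $k$ and $g\mid k$, there are thus $O(A/(gu^2))$ choices of $k'\neq k$, and none unless $g\ll A/u^2$. Therefore
\[
\sum_{k'\ne k}\big(A^2+g^{3/2}X^{1/4}\big)\ll N^\eps\Big(\frac{A^3}{u^2}+\frac{A^{3/2}X^{1/4}}{u^3}\Big)\ll N^\eps X^{1/2}.
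\]
The last step is where the choice $A=N^{1/6}$ is forced.

Hence \eqref{bessel} is $\ll N^\eps X\sum_{k\in I}\|\Phi_k\|^2$. The sets $I$ for different $n_0$ are disjoint. Summing over $n_0$ and using \eqref{norms} proves Theorem \ref{minor}, and with it Theorem \ref{main}.\qed

\section{Example packings}\label{examples}

Theorem \ref{main} passes to finite unions of orbits, so it applies wherever the hypotheses of \cite{FSZ} have been verified. This includes the $K$-Apollonian packings and the cuboctahedral packing of \cite[\S9]{FSZ}, infinitely many of the crystallographic packings of Kontorovich and Nakamura \cite{KN}, and the Eisenstein packings of Rickards and Stange \cite{RS}. In each case a lower bound for the dimension gives a numerical exponent.

For example, the Apollonian gasket has $\delta=1.30568\ldots$ by \cite{VW}. So a primitive integral Apollonian packing misses $O(N^{0.9491})$ admissible integers up to $N$. For the $3$-packings of \cite{Zh}, Lautzenheiser proved $\delta>1.327266$ (see \cite[\S7]{DL}), which gives $O(N^{0.9455})$.

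\begin{thebibliography}{99}
\bibitem{BJ} C. Bishop and P. Jones, \emph{Hausdorff dimension and Kleinian groups}, Acta Math. 179 (1997).
\bibitem{BF} J. Bourgain and E. Fuchs, \emph{A proof of the positive density conjecture for integer Apollonian circle packings}, J. Amer. Math. Soc. 24 (2011).
\bibitem{BK} J. Bourgain and A. Kontorovich, \emph{On the local-global conjecture for integral Apollonian gaskets}, with an appendix by P. Varj\'u, Invent. Math. 196 (2014).
\bibitem{DL} R. De Leo, \emph{Rigorous computation of norm exponents of real and complex self-projective IFS, with applications to circle packings, continued fractions and the Levitt--Yoccoz gaskets}, arXiv:2611.36932.
\bibitem{DI} J.-M. Deshouillers and H. Iwaniec, \emph{Kloosterman sums and Fourier coefficients of cusp forms}, Invent. Math. 70 (1982).
\bibitem{FS} E. Fuchs and K. Sanden, \emph{Some experiments with integral Apollonian circle packings}, Exp. Math. 20 (2011).
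\bibitem{FSZ} E. Fuchs, K. E. Stange and X. Zhang, \emph{Local-global principles in circle packings}, Compos. Math. 155 (2019). Numbering as in arXiv:1707.06708.
\bibitem{Ga} A. Gamburd, \emph{On the spectral gap for infinite index ``congruence'' subgroups of $\SL_2(\Z)$}, Israel J. Math. 127 (2002).
\bibitem{GLMWY} R. Graham, J. Lagarias, C. Mallows, A. Wilks and C. Yan, \emph{Apollonian circle packings: number theory}, J. Number Theory 100 (2003).
\bibitem{HKRS} S. Haag, C. Kertzer, J. Rickards and K. E. Stange, \emph{The local-global conjecture for Apollonian circle packings is false}, Ann. of Math. 200 (2024).
\bibitem{Iw} H. Iwaniec, \emph{Topics in classical automorphic forms}, Amer. Math. Soc., 1997.
\bibitem{KN} A. Kontorovich and K. Nakamura, \emph{Geometry and arithmetic of crystallographic sphere packings}, Proc. Natl. Acad. Sci. USA 116 (2019).
\bibitem{MV} H. Montgomery and R. Vaughan, \emph{Multiplicative number theory I}, Cambridge Univ. Press, 2007.
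\bibitem{RS} J. Rickards and K. E. Stange, \emph{Eisenstein circle packings and the Eisenpint Schmidt arrangement}, arXiv:2605.16053.
\bibitem{Sa} P. Sarnak, \emph{Letter to J. Lagarias}, 2007.
\bibitem{SX} P. Sarnak and X. Xue, \emph{Bounds for multiplicities of automorphic representations}, Duke Math. J. 64 (1991).
\bibitem{Se} A. Selberg, \emph{On the estimation of Fourier coefficients of modular forms}, Proc. Sympos. Pure Math. 8 (1965).
\bibitem{SSWWZ} H. Shi, W. Shi, I. Whitehead, H. Williams-Tracy and J. Z. Zhang, \emph{The local-global conjecture is false for generalized circle packings}, arXiv:2510.21702.
\bibitem{VW} P. Vytnova and C. Wormell, \emph{Hausdorff dimension of the Apollonian gasket}, Invent. Math. 239 (2025).
\bibitem{Zh} X. Zhang, \emph{On the local-global principle for integral Apollonian 3-circle packings}, J. Reine Angew. Math. 737 (2018).
\end{thebibliography}
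\end{document}
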